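\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Volumes of simplices and $\Delta$-modular matrices]{Volumes of simplices, $\Delta$-modular matrices and a Beck-type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integer matrix with $r$ independent rows, whose $r\times r$ minors are at most $\Delta$ in absolute value, has at most $\binom{r+1}{2}+20r(\Delta-1)$ nonzero columns that are distinct up to sign. This holds for all $r$ and $\Delta$ and is best possible apart from the constant $20$. It settles the order of magnitude in the column number problem.

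A similar bound holds for real vectors. It implies that among the simplices spanned by $n\geq (d+1)(d+2)$ points of $\R^d$, not all in a hyperplane, the ratio of the largest volume to the smallest nonzero volume is at least $\frac{n}{140(d+1)}$. This answers a question of Erd\H os, Purdy and Straus up to an absolute constant. Both results rest on a Beck-type theorem for the number of lines through a point, proved by convexity and double counting.
\end{abstract}

\maketitle

\section{Introduction}

Many problems of combinatorial geometry ask how much the sizes of the figures spanned by a large point set are forced to vary. Let $f_d(n)$ be the infimum, over sets of $n$ points in $\R^d$ not contained in a hyperplane, of the ratio between the largest and the smallest volume of a nondegenerate simplex with vertices in the set. Erd\H os, Purdy and Straus (\cite{EPS}) proved that $f_2(n)=\lfloor\frac{n-1}{2}\rfloor$ for $n>37$ and raised the question in higher dimensions. Evenly spaced points on $d$ parallel lines give $f_d(n)\leq\lfloor\frac{n-1}{d}\rfloor$, which is expected to be the truth for large $n$. Triangulating the convex hull gives a lower bound linear in $n$, but its constant decays very rapidly with $d$.

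The companion problem of counting distinct volumes was solved in the plane by Pinchasi (\cite{Pi}), and a linear bound in each fixed dimension is due to Dumitrescu and T\'oth (\cite{DT}). Over finite fields it was studied by Iosevich, Rudnev and Zhai (\cite{IRZ}). They use a version of Beck's theorem (\cite{Be}) to select a point from which the set is seen along many lines, and then work with the determinants pinned at that point. We also work with projections from a point.

\vskip.125in

The lattice version of the ratio problem has its own history in integer programming and matroid theory. Call a finite set $A\subset\Z^r\setminus\{0\}$ an \emph{integer system of rank $r$} if it spans $\R^r$ and contains no two opposite vectors, and put
$$\Delta(A)=\max\{|\det(a_1,\ldots,a_r)|:\ a_i\in A\}.$$
The \emph{column number problem} asks for the largest size $g(\Delta,r)$ of an integer system of rank $r$ with $\Delta(A)\leq\Delta$. Heller (\cite{He}) proved in 1957 that $g(1,r)=\binom{r+1}{2}$. Lee, Paat, Stallknecht and Xu (\cite{LPSX}) proved that
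\begin{equation}\label{lpsx}
\binom{r+1}{2}+r(\Delta-1)\ \leq\ g(\Delta,r)\ \leq\ \Delta^2\binom{r+1}{2}
\end{equation}
and conjectured that the lower bound is exact. Averkov and Schymura (\cite{AS}) found slightly larger examples for $\Delta\in\{4,8,16\}$ and showed that $g(\Delta,r)=O(r^4\Delta)$.

For pairwise non-parallel vectors and $r$ sufficiently large in terms of $\Delta$, Geelen, Nelson and Walsh (\cite{GNW}) obtained the bound $\binom{r+1}{2}+O_\Delta(r)$. Paat, Stallknecht, Walsh and Xu (\cite{PSWX}) improved it to $\binom{r+1}{2}+80\Delta^7r$. These results leave open whether the lower bound in (\ref{lpsx}) has the right order of magnitude. We show that it does, and that this is true even of its second term.

\vskip.125in

To treat both problems together, define a \emph{configuration of rank $r$} to be a finite set $A$ of nonzero, pairwise non-parallel vectors spanning an $r$-dimensional real vector space. Put
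$$\rho(A)=\frac{\max|\det(a_1,\ldots,a_r)|}{\min|\det(a_1,\ldots,a_r)|},$$
where both extrema are taken over bases contained in $A$. In rank zero we set $\rho(A)=\Delta(A)=1$.

We use projective language: the elements of $A$ are \emph{points}, and linear subspaces of dimension two and three are \emph{lines} and \emph{planes}. If $U$ is a subspace spanned by points of $A$, then $A/U$ denotes a configuration obtained by taking the nonzero images of $A$ modulo $U$ and keeping one vector from each parallel class. Everything below holds for any choice of these representatives. For $z\in A$ we write $A/z$ for $A/\R z$, so that $|A/z|$ is the number of lines joining $z$ to the other points of $A$.

\subsection{Statement of results:}

Our main theorem has a real and an integer form.

\begin{theorem}\label{main} Let $r\geq1$.

\vskip.125in

i) Every configuration $A$ of rank $r$ satisfies
$$|A|\leq\binom{r+1}{2}+70\,r\,(\rho(A)-1).$$

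ii) For every positive integer $\Delta$,
$$g(\Delta,r)\leq\binom{r+1}{2}+20\,r\,(\Delta-1).$$
\end{theorem}

\begin{remark}\label{sharp}
The lower bound in (\ref{lpsx}) comes from the vectors $e_i$ and $e_i-e_j$, $i<j$, together with $te_1$ and $te_1-e_i$ for $2\leq t\leq\Delta$ and $2\leq i\leq r$. Thus $g(\Delta,r)-\binom{r+1}{2}$ is now known within a factor of $20$ for all $r$ and $\Delta$. Deleting the vectors $te_1$ leaves a configuration of size $\binom{r+1}{2}+(r-1)(\Delta-1)$ with $\rho\leq\Delta$. So part i) is sharp in the same sense when $r\geq2$ and $\rho\geq2$. We do not determine the best constants.
\end{remark}

\begin{remark}
For real vectors, the bound $|A|=O(r^4\rho(A))$ follows from work of Dadush, Eisenbrand, Pinchasi, Rothvoss and Singer (\cite{DEPRS}). They bound the size of a complex configuration in terms of the longest line that occurs in any of its projections $A/U$. See also the recent paper of Kroeker and Lund (\cite{KL}) on point degrees in complex configurations and matroid density.

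In our setting these lines have $O(\rho)$ points, but over the complex numbers this information alone cannot give a better bound than $r^2\rho$. Indeed, there are $r+t\binom r2$ vectors $e_i$ and $e_i-\zeta e_j$ with $i<j$ and $\zeta^t=1$, and the lines in their projections have at most $t+2$ points. Theorem \ref{main} replaces $r^2\rho$ by $r^2+r\rho$.
\end{remark}

We prove Theorem \ref{main} by projecting from one point at a time, and the next theorem controls the number of points lost in a projection. Call a configuration $A$ \emph{thin} if $A/U$ has no four collinear points whenever $U$ is spanned by at most three points of $A$. The case $U=\{0\}$ is included.

\begin{theorem}\label{beck} (A Beck-type theorem.) Let $A$ be a configuration of rank $r\geq1$.

\vskip.125in

i) Every $z\in A$ satisfies $|A/z|\geq|A|-1-4(r-1)\rho(A)$.

\vskip.125in

ii) If $A$ is thin, then some $z\in A$ satisfies $|A/z|=|A|-m$, where $m\geq1$ and $\binom{m+1}{2}\leq|A|$.
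\end{theorem}

\begin{remark}
Part i) is sharp up to the constant $4$, as one sees by projecting the configuration in Remark \ref{sharp} from $e_1$. The vectors $e_i$ and $e_i-e_j$ give equality in part ii).
\end{remark}

\begin{remark}
In \cite{IRZ} a positive proportion of the possible lines through the pin is enough. We may have to pin $r$ times, so we need additive control of the loss. Several of our ingredients have precedents in matroid theory. Induction by projection, with a count of the long lines near a point, is used by Kung (\cite{Ku}) and in \cite{GNW}, \cite{PSWX}, \cite{DEPRS}. The multiplicativity of determinants in Lemma \ref{factor} is also exploited in \cite{GNW} and \cite{PSWX}. Our main new tool is Lemma \ref{cells}, which makes the cost of \emph{every} projection linear in both $r$ and $\rho$.
\end{remark}

We record two consequences. The first determines $f_d(n)$ up to an absolute constant. The second shows that for fixed $r$ and large $\Delta$ the lower bound in (\ref{lpsx}) is within a factor of two of the truth.

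\begin{corollary}\label{cor} The following estimates hold.

\vskip.125in

i) If $d\geq2$ and $n\geq(d+1)(d+2)$, then
$$\frac{n}{140(d+1)}\leq f_d(n)\leq\left\lfloor\frac{n-1}{d}\right\rfloor.$$

ii) If $r\geq2$ and $\Delta\geq1$, then
$$g(\Delta,r)\leq(2r-1)\Delta+80\,r\Delta^{1-\frac1r}+\binom r2.$$
\end{corollary}

A quadratic threshold for $n$ is necessary in part i). The product of two simplices of about equal dimension has about $d^2/4$ vertices, and all nondegenerate simplices on these vertices have the same volume. Whether $f_d(n)$ is exactly $\lfloor\frac{n-1}{d}\rfloor$ for $d\geq3$ and large $n$ is not decided here.

\section{Proof of part i) of Theorem \ref{main}}

\subsection{Convexity mechanism}\label{convexsection}

We use Brunn's theorem in the following form. Among parallel hyperplane sections of a convex body symmetric about the origin, the section through the origin has the largest volume.

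Let $q_1,\ldots,q_N$ span $\R^k$. We call $B\subseteq\{1,\ldots,N\}$ a \emph{basis} if $(q_b)_{b\in B}$ is a basis of $\R^k$. In that case we write
$$D_B=|\det(q_b:\,b\in B)|,\qquad q_j=\sum_{b\in B}\alpha^B_{jb}\,q_b.$$

\begin{lemma}\label{cells}
Let $k\geq1$, and let $q_1,\ldots,q_N$ be nonzero, pairwise non-parallel vectors spanning $\R^k$. Suppose that the numbers $\omega_j\geq0$ and $\kappa_j>0$ satisfy
\begin{equation}\label{hyp}
\sum_{b\in B}|\alpha^B_{jb}|\,\omega_b\leq\kappa_j
\end{equation}
for every basis $B$ and every $1\leq j\leq N$. Then
$$\sum_{j=1}^N\frac{\omega_j}{\kappa_j}\leq k.$$
\end{lemma}

\begin{proof}
If $k=1$, then $N=1$ and the claim is (\ref{hyp}). Let $k\geq2$, and consider the symmetric convex polytope
$$K=\{x\in\R^k:\ |x\cdot q_j|\leq\kappa_j\ \mbox{ for all }j\}.$$
The hyperplanes $H_j=q_j^\perp$ are distinct. They cut $\R^k$ into closed cones with nonempty interiors, which we call cells.

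Fix a cell $C=\{x:\ \sigma_j\,x\cdot q_j\geq0\mbox{ for all }j\}$, where $\sigma_j=\pm1$. The polyhedron
$$\{x:\ \sigma_j\,x\cdot q_j\geq\omega_j\ \mbox{ for all }j\}\subseteq C$$
contains a large multiple of any interior point of $C$. It contains no affine line, since the $q_j$ span $\R^k$. Hence it has a vertex $x_C$, and there is a basis $B$ such that $|x_C\cdot q_b|=\omega_b$ for all $b\in B$. By (\ref{hyp}) we have $|x_C\cdot q_j|\leq\kappa_j$ for every $j$. Thus $x_C\in C\cap K$, and its distance from $H_j$ is at least $\omega_j/\|q_j\|$.

Decompose the polytope $C\cap K$ into pyramids with apex $x_C$ over its facets, and keep only the facets that lie in the hyperplanes $H_j$. This gives
$$\vol_k(C\cap K)\geq\frac1k\sum_j\frac{\omega_j}{\|q_j\|}\vol_{k-1}(C\cap K\cap H_j).$$
Almost every point of $H_j$ belongs to exactly two cells. Summing over the cells, we obtain
\begin{equation}\label{pyramids}
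\vol_k(K)\geq\frac2k\sum_j\frac{\omega_j}{\|q_j\|}\vol_{k-1}(K\cap H_j).
\end{equation}

On the other hand, $K$ lies in a slab of width $2\kappa_j/\|q_j\|$ parallel to $H_j$. By Brunn's theorem,
$$\vol_{k-1}(K\cap H_j)\geq\frac{\|q_j\|}{2\kappa_j}\vol_k(K).$$
Substituting this into (\ref{pyramids}) and dividing by $\vol_k(K)$ proves the lemma.
\end{proof}

We also need an estimate for the points on a single line.

\begin{lemma}\label{planar}
Let $(t_1,h_1),\ldots,(t_m,h_m)\in\R^2$ be pairwise non-parallel, with $m\geq2$, $\min t_i=1$ and $\max t_i=T$. Let $\mu=\min_{i\neq j}|t_ih_j-t_jh_i|$. Let $M$ be the convex hull of the vectors $\pm(t_i,h_i)$, and let $\ell$ be the length of the interval $I=\{h:\,(1,h)\in M\}$. Then
$$m-1\leq\frac{2T\ell}{\mu}.$$
\end{lemma}

\begin{proof}
Order the vectors by their slopes $h_i/t_i$. The $m-1$ triangles formed by the origin and two consecutive vectors have disjoint interiors and lie in $M$. Each has area at least $\mu/2$. Let $Y$ be their union.

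All the slopes belong to $I$, so for $0\leq t\leq1$ the vertical section of $Y$ at $t$ has length at most $t\ell$. The length of the vertical section of $M$ is an even concave function on $[-T,T]$, so for $1\leq t\leq T$ it is at most $\ell$. Hence $(m-1)\mu/2\leq\ell/2+(T-1)\ell\leq T\ell$.
\end{proof}

\subsection{The Beck-type theorem}\label{becksection}

\begin{proof}[Proof of part i) of Theorem \ref{beck}]
The case $r=1$ is trivial, so let $k=r-1\geq1$ and $\rho=\rho(A)$. Choose coordinates $\R^k\times\R$ in which $z$ lies on the last axis and the smallest nonzero absolute value of a determinant of $r$ points of $A$ is $1$. By multilinearity, any $r$ vectors in the convex hull of $A\cup(-A)$ have determinant at most $\rho$ in absolute value.

Let $N=|A/z|$, and suppose that the $j$-th line through $z$ carries $m_j$ points other than $z$. After changing signs, we may write these points as $(tq_j,h)$, where $q_j\in\R^k$ is fixed, the least value of $t$ is $1$, and the greatest is $T_j$. The vectors $q_j$ are pairwise non-parallel and span $\R^k$.

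If $m_j\geq2$, let $\mu_j$, $I_j$, $\ell_j$ be given by Lemma \ref{planar} for the pairs $(t,h)$, and put $\omega_j=\ell_j/\mu_j$. If $m_j=1$ and the point is $(q_j,h)$, put $I_j=\{h\}$ and $\ell_j=\omega_j=0$. In both cases
\begin{equation}\label{mj}
m_j-1\leq2T_j\omega_j.
\end{equation}

Fix a basis $B$. We claim that
\begin{equation}\label{small}
\omega_b\leq D_B\,\ell_b\qquad\mbox{for all }b\in B.
\end{equation}
We may assume that $m_b\geq2$. Take two points of the $b$-th line that attain $\mu_b$, and a point with $t=1$ from each of the other lines indexed by $B$. These $r$ points have determinant $\pm\mu_bD_B\neq0$. So $\mu_bD_B\geq1$, which gives (\ref{small}).

Next fix any $j$, possibly in $B$, and a point $(T_jq_j,h)$ of $A$. For any choice of $h_b\in I_b$, the determinant of this point and the $k$ vectors $(q_b,h_b)$, $b\in B$, has absolute value
$$D_B\Big|h-T_j\sum_{b\in B}\alpha^B_{jb}h_b\Big|\leq\rho.$$
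As the $h_b$ vary independently, the expression between the bars runs through an interval of length $T_j\sum_b|\alpha^B_{jb}|\ell_b$. Together with (\ref{small}), this yields
$$T_j\sum_{b\in B}|\alpha^B_{jb}|\,\omega_b\leq D_BT_j\sum_{b\in B}|\alpha^B_{jb}|\,\ell_b\leq2\rho.$$

Lemma \ref{cells} therefore applies with $\kappa_j=2\rho/T_j$ and gives $\sum_jT_j\omega_j\leq2k\rho$. By (\ref{mj}),
$$|A|-|A/z|=1+\sum_j(m_j-1)\leq1+4k\rho,$$
as required.
\end{proof}

For part ii) we use the Sylvester--Gallai theorem: every finite non-collinear subset of the real projective plane has a line containing exactly two of its points.

\begin{lemma}\label{seven}
Let $A$ be thin, and let $U$ be spanned by at most two points of $A$. Then no plane contains seven points of $A/U$.
\end{lemma}

\begin{proof}
Suppose that there are seven such points. No four of them are collinear, and some line contains exactly two of them, say $x$ and $y$. Joining $x$ to the remaining five points takes at least three more lines. Projecting from $x$ therefore produces four collinear points, contrary to thinness.
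\end{proof}

\begin{proof}[Proof of part ii) of Theorem \ref{beck}]
Every line contains at most three points of $A$. Call a line \emph{long} if it contains three. Let $z\in A$ lie on the least number of long lines, and denote these lines by $L_1,\ldots,L_\tau$. Then $|A/z|=|A|-(\tau+1)$, so we must show that $|A|\geq\binom{\tau+2}{2}$.

Let $X$ be the set of the $2\tau$ points of $A\setminus\{z\}$ on the lines $L_i$, and let $S=A\setminus(X\cup\{z\})$. For $v\in X$, write $v^*$ for the third point of the line $zv$. For $w\in S$ put
$$F(w)=\{v\in X:\ \mbox{the line $vw$ is long}\}.$$
Call $w\in S$ \emph{light} if $|F(w)|\leq4$, and \emph{heavy} otherwise. We use the following observation twice.

\begin{itemize}
\item[$(*)$] Let $v\in F(w)$, and let $x$ be the third point of the line $vw$. Then $v^*\equiv\beta z+\gamma w$ modulo $\R x$, with $\beta,\gamma\neq0$.
\end{itemize}

\noindent This holds because $v^*$ is a combination of $z$ and $v$, and $x$ is a combination of $v$ and $w$, with all four coefficients nonzero.

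\medskip

\emph{Step 1. If $w$ is heavy, then a plane through $z$ and $w$ contains at most one of the lines $L_i$.}

Suppose that such a plane $\Pi$ contains two of them. Together with $w$ they account for six points of $A$, so by Lemma \ref{seven} there are no others in $\Pi$. In particular $|X\cap\Pi|=4$, and there is a point $v\in F(w)\setminus\Pi$. The third point $x$ of the line $vw$ also lies outside $\Pi$, so the quotient map modulo $\R x$ is injective on $\Pi$. By $(*)$, the image of $v^*$ is a third point on the image of the line $zw$. This gives seven coplanar points in $A/x$, contrary to Lemma \ref{seven}.

\medskip

\emph{Step 2. If $w$ is heavy, then no linear subspace of dimension at most four contains $z$, $w$ and $F(w)$.}

Since $|F(w)|\geq5$, such a subspace would contain three of the lines $L_i$. None of them passes through $w$, and by Step 1 their images modulo $\R w$ are distinct. These images are three coplanar lines through the image of $z$, each with three points of $A/w$. Again we have seven coplanar points.

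\medskip

\emph{Step 3. Every long line that meets $X$ and misses $z$ contains a light point.}

Let the points of the line be $u\in X$, $w_1$ and $w_2$, and let $\Pi$ be the plane spanned by the line and $z$. If both $w_1$ and $w_2$ were in $X$, then $\Pi$ would contain three of the $L_i$, and hence seven points of $A$. So we may assume that $w_1\in S$.

Suppose that the line has no light point. Then $w_1$ is heavy. By Step 1 we have $w_2\notin X$, so $w_2$ is heavy as well. By Step 2 we can choose
$$v_1\in F(w_1)\setminus\Pi,\qquad v_2\in F(w_2)\setminus(\Pi+\R v_1).$$
Let $x_i$ be the third point of the line $v_iw_i$. Modulo $\Pi$ it is a nonzero multiple of $v_i$, so $U=\R x_1+\R x_2$ meets $\Pi$ only in the origin. The quotient map modulo $U$ is thus injective on $\Pi$. By $(*)$, the images of
$$z,\quad u,\ u^*,\quad w_1,\ v_1^*,\quad w_2,\ v_2^*$$
are seven distinct points in the image of $\Pi$. This contradicts Lemma \ref{seven}.

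\medskip

Now count the pairs $(u,L)$ in which $u\in X$ and $L$ is a long line through $u$ that misses $z$. By the choice of $z$, there are at least $2\tau(\tau-1)$ of them. By Step 3, each gives a pair $(u,w)$ with $w\in L$ light and $u\in F(w)$, and this pair determines $L$. Hence $2\tau(\tau-1)\leq4|S|$, and
$$|A|=1+2\tau+|S|\geq1+2\tau+\binom{\tau}{2}=\binom{\tau+2}{2}.$$
Theorem \ref{beck} is proved.
\end{proof}

\subsection{Combining the two projection estimates}\label{combinesection}

If $A$ is thin, we can project from a point at very little cost. If it is not, the next lemma shows that at most five projections reduce $\rho(A)$ by a constant factor.

\begin{lemma}\label{factor}
If the subspace $U$ is spanned by points of a configuration $A$, then
$$\rho(A\cap U)\,\rho(A/U)\leq\rho(A).$$
If $U$ is a line with at least four points of $A$, then $\rho(A\cap U)\geq\sqrt2$.
\end{lemma}

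\begin{proof}
Let $s=\dim U$, and let a bar denote the image modulo $U$. With compatible volume forms on $U$ and on the quotient, we have
\begin{equation}\label{block}
\det(u_1,\ldots,u_s,x_1,\ldots,x_{r-s})=\det(u_1,\ldots,u_s)\,\det(\bar x_1,\ldots,\bar x_{r-s})
\end{equation}
for $u_i\in U$. The two factors can be maximised, or minimised among nonzero absolute values, independently. This proves the first claim.

Any four vectors $a,b,c,d$ in a two-dimensional space satisfy
\begin{equation}\label{plucker}
\det(a,b)\det(c,d)-\det(a,c)\det(b,d)+\det(a,d)\det(b,c)=0.
\end{equation}
If the vectors are pairwise non-parallel, the three terms are nonzero, and the absolute value of one is the sum of those of the other two. Hence $\rho(A\cap U)^2\geq2$.
\end{proof}

The thin case comes down to the following calculation.

\begin{lemma}\label{numeric}
Let $m,n,r$ be positive integers and let $\lambda\geq0$. If
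$$\binom{m+1}{2}\leq n\qquad\mbox{and}\qquad n-m\leq\binom r2+(r-1)\lambda,$$
then $n\leq\binom{r+1}{2}+r\lambda$.
\end{lemma}

\begin{proof}
If $m>r+\lambda$, then
$$n-m\geq\binom m2>\frac{(r+\lambda)(r+\lambda-1)}{2}\geq\binom r2+(r-1)\lambda,$$
which is impossible. So $m\leq r+\lambda$, and we add this to the second hypothesis.
\end{proof}

\begin{proof}[Proof of part i) of Theorem \ref{main}]
We use induction on $r$, starting from the trivial case of rank zero. Write $\rho=\rho(A)$. By Lemma \ref{factor}, projecting from a point never increases this ratio.

Suppose that $A$ is thin, and take $z$ and $m$ from part ii) of Theorem \ref{beck}. The induction hypothesis for $A/z$ gives
$$|A|-m\leq\binom r2+70(r-1)(\rho-1).$$
The claim follows from Lemma \ref{numeric} with $\lambda=70(\rho-1)$.

Suppose that $A$ is not thin. After at most three successive projections from points, we reach a configuration $A'$ with four points on a line $L$. Two more projections lead to $A''=A'/L$, and Lemma \ref{factor} gives
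$$1\leq\rho(A'')\leq\frac{\rho}{\sqrt2}.$$
By part i) of Theorem \ref{beck}, each of these projections loses at most $4r\rho$ points. The induction hypothesis for $A''$ now gives
$$|A|\leq20r\rho+\binom{r+1}{2}+70r\left(\frac{\rho}{\sqrt2}-1\right).$$
Since $20+70/\sqrt2<70$, the induction is complete.
\end{proof}

\section{Proof of part ii) of Theorem \ref{main}}

An integer system may contain parallel vectors, so we use a projection that keeps them apart. Let $A$ be an integer system of rank $r\geq1$, and let $z\in\Z^r$ be a primitive vector, not necessarily in $A$. Take the nonzero images of $A$ in $\Z^r/\Z z\cong\Z^{r-1}$, and keep one representative of each up to sign. The result is an integer system $A_z$ of rank $r-1$.

\begin{lemma}\label{integer}
We have $|A|-|A_z|\leq(2r-1)\Delta(A)$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(A)$ and $k=r-1$. After a unimodular change of coordinates, $z=e_r$. If $hz\in A$, we can extend it to a basis contained in $A$, whose determinant is a nonzero multiple of $h$. So $A$ contains at most $\Delta$ multiples of $z$. This proves the lemma for $r=1$, and we assume that $k\geq1$.

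After changing signs, the other vectors of $A$ have the form $(tq_j,h)$. Here $q_1,\ldots,q_N$ are pairwise non-parallel primitive vectors spanning $\R^k$, and $t\geq1$ and $h$ are integers. Let $E_{j,t}$ be the set of values of $h$ that occur with given $j$ and $t$. Let $T_j$ be the largest $t$ for which $E_{j,t}$ is nonempty. Let $\ell_j$ be the largest diameter of a nonempty $E_{j,t}$, attained at $t=t_j$. Each nonempty $E_{j,t}$ has at most $\ell_j+1$ elements and contributes one vector to $A_z$. Therefore
\begin{equation}\label{intloss}
|A|-|A_z|\leq\Delta+\sum_jT_j\ell_j.
\end{equation}

Fix a basis $B$, an index $j$ and a vector $(T_jq_j,h)\in A$. For any choice of $h_b\in E_{b,t_b}$, the determinant of this vector and the vectors $(t_bq_b,h_b)$, $b\in B$, has absolute value
$$D_B\Big(\prod_{b\in B}t_b\Big)\Big|h-T_j\sum_{b\in B}\alpha^B_{jb}\frac{h_b}{t_b}\Big|\leq\Delta.$$
Compare the largest and the smallest value of the expression between the bars. Since $D_B$ and all the $t_b$ are at least $1$, we obtain
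$$T_j\sum_{b\in B}|\alpha^B_{jb}|\,\ell_b\leq2\Delta.$$
Lemma \ref{cells}, with $\omega_j=\ell_j$ and $\kappa_j=2\Delta/T_j$, gives $\sum_jT_j\ell_j\leq2k\Delta$. The lemma now follows from (\ref{intloss}).
\end{proof}

\begin{proof}[Proof of part ii) of Theorem \ref{main}]
We show by induction on $r\geq0$ that every integer system $A$ of rank $r$ satisfies $|A|\leq\binom{r+1}{2}+20r(\Delta-1)$, where $\Delta=\Delta(A)$. We apply (\ref{block}) with the volume forms defined by the lattices $U\cap\Z^r$ and $\Z^r/(U\cap\Z^r)$, so that both factors are integers. In particular, if $z$ is primitive and $sz\in A$ for some $s\geq1$, then $\Delta(A_z)\leq\Delta/s$.

If all the vectors of $A$ are primitive, then $A$ is a configuration. Suppose that this is so and that $A$ is thin. Take $z$ and $m$ from part ii) of Theorem \ref{beck}. Then
$$|A|-m=|A/z|\leq|A_z|\leq\binom r2+20(r-1)(\Delta-1),$$
and Lemma \ref{numeric} with $\lambda=20(\Delta-1)$ gives the result.

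In all other cases, we claim that at most five projections lead to a system $A''$ of smaller rank with $\Delta(A'')\leq\Delta/2$, and that none of them increases $\Delta$. If $A$ contains a non-primitive vector, one projection in its direction suffices.

Otherwise $A$ is a configuration that is not thin. At most three projections, each in the direction of a vector of the current system, then produce four pairwise non-parallel vectors in a two-dimensional subspace $L$. By (\ref{plucker}), their six determinants relative to the lattice in $L$ cannot all be $\pm1$. So one of them is at least $2$ in absolute value. Two more projections, in the directions of the corresponding two vectors, factor out $L$. The claim follows from (\ref{block}).

By Lemma \ref{integer}, each projection loses at most $2r\Delta$ vectors. The induction hypothesis for $A''$ gives
$$|A|\leq10r\Delta+\binom{r+1}{2}+20r\left(\frac\Delta2-1\right)=\binom{r+1}{2}+20r(\Delta-1).$$
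Theorem \ref{main} is proved.
\end{proof}

\section{Proof of Corollary \ref{cor}}

\begin{proof}
For part i), let $P\subset\R^d$ be a set of $n$ points not contained in a hyperplane. The vectors $(1,x)$, $x\in P$, form a configuration $A$ of rank $d+1$. Its determinants are $\pm d!$ times the volumes of the simplices spanned by $P$. Since $\binom{d+2}{2}\leq n/2$, part i) of Theorem \ref{main} gives
$$\rho(A)\geq1+\frac{n-\binom{d+2}{2}}{70(d+1)}\geq\frac{n}{140(d+1)}.$$

The upper bound is the example from \cite{EPS}. Distribute $n$ points as evenly as possible, at consecutive integer heights, on the vertical lines over the $d$ vertices of a simplex in $\R^{d-1}$. A nondegenerate simplex meets all $d$ lines and has two vertices on one of them. Its volume is a fixed multiple of the distance between these two vertices, which is an integer between $1$ and $\lceil n/d\rceil-1=\lfloor\frac{n-1}{d}\rfloor$.

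\vskip.125in

For part ii), let $A$ be an integer system of rank $r$ with $\Delta(A)\leq\Delta$. We may assume that $|A|\geq\Delta$. Put $p=\lfloor\Delta^{1/r}\rfloor\geq\frac12\Delta^{1/r}$. The set $A\cup\{0\}$ has more than $p^r$ elements, so two of them, $u\neq v$, are congruent modulo $p$. Write $u-v=sz$ with $z$ primitive and $s\geq p$. For any $x_1,\ldots,x_{r-1}\in A$,
$$s\,|\det(z,x_1,\ldots,x_{r-1})|=|\det(u-v,x_1,\ldots,x_{r-1})|\leq2\Delta.$$
Hence $\Delta(A_z)\leq4\Delta^{1-1/r}$. By Lemma \ref{integer} and part ii) of Theorem \ref{main},
$$|A|\leq(2r-1)\Delta+|A_z|\leq(2r-1)\Delta+\binom r2+80\,r\Delta^{1-\frac1r},$$
as claimed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G. Averkov and M. Schymura, \emph{On the maximal number of columns of $\Delta$-modular integer matrices: bounds and computations}, Math. Program. \textbf{206} (2024), 61--89.

\bibitem{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H os in combinatorial geometry}, Combinatorica \textbf{3} (1983), 281--297.

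\bibitem{DEPRS} D. Dadush, F. Eisenbrand, R. Pinchasi, T. Rothvoss and N. Singer, \emph{Excluding a line minor via design matrices and column bounds for the circuit imbalance measure}, preprint (2025).

\bibitem{DT} A. Dumitrescu and C. D. T\'oth, \emph{On the number of tetrahedra with minimum, unit, and distinct volumes in three-space}, Combin. Probab. Comput. \textbf{17} (2008), 203--224.

\bibitem{EPS} P. Erd\H os, G. Purdy and E. G. Straus, \emph{On a problem in combinatorial geometry}, Discrete Math. \textbf{40} (1982), 45--52.

\bibitem{GNW} J. Geelen, P. Nelson and Z. Walsh, \emph{Excluding a line from complex-representable matroids}, Mem. Amer. Math. Soc. (2024).

\bibitem{He} I. Heller, \emph{On linear systems with integral valued solutions}, Pacific J. Math. \textbf{7} (1957), 1351--1364.

\bibitem{IRZ} A. Iosevich, M. Rudnev and Y. Zhai, \emph{Areas of triangles and Beck's theorem in planes over finite fields}, Combinatorica \textbf{35} (2015), 295--308.

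\bibitem{KL} M. E. Kroeker and B. Lund, \emph{Ordinary lines, point degrees, and matroid density}, arXiv:2610.21415 (2026).

\bibitem{Ku} J. P. S. Kung, \emph{The long-line graph of a combinatorial geometry. II. Geometries representable over two fields of different characteristics}, J. Combin. Theory Ser. B \textbf{50} (1990), 41--53.

\bibitem{LPSX} J. Lee, J. Paat, I. Stallknecht and L. Xu, \emph{Polynomial upper bounds on the number of differing columns of $\Delta$-modular integer programs}, Math. Oper. Res. \textbf{48} (2023), 2267--2286.

\bibitem{PSWX} J. Paat, I. Stallknecht, Z. Walsh and L. Xu, \emph{On the column number and forbidden submatrices for $\Delta$-modular matrices}, SIAM J. Discrete Math. \textbf{38} (2024), 1--18.

\bibitem{Pi} R. Pinchasi, \emph{The minimum number of distinct areas of triangles determined by a set of $n$ points in the plane}, SIAM J. Discrete Math. \textbf{22} (2008), 828--831.

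\end{thebibliography}

\end{document}
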